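\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noend]{algpseudocode}
\usepackage{algorithm}
\usepackage{xspace}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tOh}{\tilde{\mathcal{O}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\SUM}{\Sigma}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\SubsetSum}{\textsc{SubsetSum}\xspace}
\newcommand{\ModSubsetSum}{\textsc{ModularSubsetSum}\xspace}
\newcommand{\Walk}{\mathtt{Walk}}

\begin{document}

\title{Subset Sum in Near-Linear Pseudopolynomial Time\\ and Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

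\begin{abstract}
In \SubsetSum we have to decide whether some of $n$ given positive integers add up to a target~$t$. Bringmann [SODA'17] solved this problem in time $\tOh(n+t)$ and, under the Extended Riemann Hypothesis, in time $\tOh(nt)$ and space $\tOh(n\log t)$. He asked whether the time of the first algorithm and the space of the second can be attained together. The best space bound for near-linear time so far is quadratic in~$n$ [Sajith'25].

We answer the question affirmatively and unconditionally, with a randomized algorithm that runs in time $\tOh(n+t)$ and uses $\Oh(n)$ words of memory. More generally, we obtain time $\tOh(nt/s)$ and space $\tOh(s)$ for every $s\le\min\{n,t\}$. For $n\le t$ this lowers the time--space product in the trade-off of Jin, Vyas and Williams [SODA'21] from $t^2$ to $nt$. We also solve \SubsetSum modulo any $m$ in time $\tOh(n+m)$ and space $\tOh(n)$.

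The key step is to replace the usual product generating function by a Toeplitz-plus-Hankel determinant. It describes the same subsets, but can be evaluated along a geometric progression in polylogarithmic amortized time per point.
\end{abstract}

\section{Introduction}

An instance of \SubsetSum consists of a multi-set $Z$ of $n$ positive integers and a target $t$, and the task is to decide whether $t$ is the sum of a subset of $Z$. Bellman's dynamic program~\cite{Bellman} takes time $\Oh(nt)$ and keeps a table with $t$ entries. Both costs have been reduced, by two separate lines of work.

The first line concerns time. Following Koiliaris and Xu~\cite{KX}, Bringmann~\cite{Bringmann} reached randomized time\footnote{In this paper $\tOh$ hides factors polylogarithmic in $n+t$, or in $n+m$ when we work modulo $m$. Hence $\tOh(n\log t)$ and $\tOh(n)$ denote the same bound.} $\tOh(n+t)$. Jin and Wu~\cite{JW} gave an algebraic proof of this bound, and Chan~\cite{Chan} derandomized it. Time $t^{1-\varepsilon}2^{o(n)}$ would refute the Strong Exponential Time Hypothesis (SETH)~\cite{ABHS}. All of these algorithms keep a table of length at least $t$, which may be exponential in the size of the input.

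The second line concerns space. Lokshtanov and Nederlof~\cite{LN} showed that pseudopolynomial time is compatible with polynomial space, and Kane~\cite{Kane} gave a simple algorithm in logarithmic space. Bringmann~\cite{Bringmann} obtained time $\tOh(nt)$ and space $\tOh(n\log t)$ under the Extended Riemann Hypothesis (ERH). Jin, Vyas and Williams~\cite{JVW} removed the hypothesis and made the space essentially logarithmic. None of these algorithms is faster than Bellman's.

Bringmann~\cite{Bringmann} left open whether the two lines meet:
\begin{center}
\emph{Can \SubsetSum be solved in time $\tOh(n+t)$ and space $\tOh(n\log t)$?}
\end{center}
The closest earlier result is in a preprint of Sajith~\cite{Sajith}, which gives near-linear time with space $\tOh(n^2+n\log^2t)$. Once $n\ge\sqrt t$, this is no smaller than the table.

\paragraph{Linear Space}
Our main result settles the question. The working memory is within a constant factor of the number of words occupied by the input.

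\begin{thm}[Section~\ref{sec:main}]\label{thm:main}
\SubsetSum has a randomized algorithm that runs in time $\tOh(n+t)$ and uses $\Oh(n)$ words of $\Oh(\log(n+t))$ bits. It rejects every no-instance and accepts every yes-instance with probability $1-\Oh(1/(n+t))$.
\end{thm}

For the decision problem, this subsumes both main theorems of~\cite{Bringmann}. It needs no unproven hypothesis.

\paragraph{Sublinear Space}
With less memory the running time grows only in inverse proportion.

\begin{thm}[Section~\ref{sec:tradeoff}]\label{thm:tradeoff}
For every $1\le s\le\min\{n,t\}$, \SubsetSum can be solved in time $\tOh(nt/s)$ and space $\tOh(s)$, with the error guarantee of Theorem~\ref{thm:main}.
\end{thm}

For $n\le t$, the previous trade-off~\cite{JVW} needs time $\tOh(t^2/s)$, so it beats Bellman's running time only when $s$ exceeds $t/n$. Theorem~\ref{thm:tradeoff} saves a polynomial factor already in space $n^{\varepsilon}$. It also provides the interpolation between time $\tOh(nt)$ and time $\tOh(n+t)$ that Sajith~\cite{Sajith} asked for. Table~\ref{tab} compares the bounds.

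\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{llll}
\hline
Reference & Time & Space & Remark\\
\hline
Lokshtanov and Nederlof~\cite{LN} & $\tOh(n^3t)$ & $\tOh(n^2)$ & deterministic\\
Bringmann~\cite{Bringmann} & $\tOh(t)$ & $\tOh(t)$ & derandomized in~\cite{Chan}\\
Bringmann~\cite{Bringmann} & $\tOh(nt)$ & $\tOh(n)$ & under ERH\\
Jin, Vyas and Williams~\cite{JVW} & $\tOh(nt)$ & $\tOh(1)$ & \\
Jin, Vyas and Williams~\cite{JVW} & $\tOh(t^2/s)$ & $\tOh(s)$ & $t/n\le s\le t$\\
Sajith~\cite{Sajith} & $\tOh(t)$ & $\tOh(n^2)$ & \\
\hline
Theorem~\ref{thm:main} & $\tOh(t)$ & $\Oh(n)$ & \\
Theorem~\ref{thm:tradeoff} & $\tOh(nt/s)$ & $\tOh(s)$ & $1\le s\le n$\\
\hline
\end{tabular}
\caption{Time and space (in words) for \SubsetSum with $n\le t$.}\label{tab}
\end{table}

\paragraph{Sums Modulo $m$}
In \ModSubsetSum the sum only has to be congruent to $t$ modulo a given $m$. Near-linear algorithms are known~\cite{ABJTW,LeLe}, but they store the set of all attainable residues. Our method avoids this as well.

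\begin{thm}[Section~\ref{sec:modular}]\label{thm:modular}
\ModSubsetSum can be solved in time $\tOh(n+m)$ and space $\tOh(n)$, with one-sided error probability $\Oh(1/(n+m))$.
\end{thm}

We know of no earlier near-linear time algorithm for this problem whose space is polynomial in $n$ and $\log m$.

\subsection{Techniques}

\paragraph{The Bottleneck}
As in~\cite{LN,Kane}, we construct a polynomial $F(x)$ whose exponents are subset sums, and we recover its coefficient at $x^t$ as a weighted sum of its values at roots of unity. Those values need not be stored. Layer splitting and color-coding~\cite{Bringmann} bring the degree, and hence the number of evaluations, down to $\tOh(t)$. However, the resulting polynomial is still a product of up to $\tOh(n)$ factors, and multiplying them at every point costs $\tOh(nt)$. Evaluating in batches, as in~\cite{JVW,Sajith}, is the natural remedy. For linear space one has to obtain $n$ values in time $\tOh(n)$, and we do not know how to do this for such a product.

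\paragraph{A Determinant Instead of a Product}
The coefficient that a subset receives is irrelevant as long as it is non-zero. We use this freedom to pick a polynomial that is easier to evaluate. For a set $B$ of integers and a size bound $\ell$, let
\[
F_B(x)=\det\Big(g_{u-v}+\sum_{a\in B}y_a\,x^{a}z_a^{\,u+v}\Big)_{0\le u,v<\ell},
\]
where the $z_a$ are distinct non-zero field elements and the $g_u,y_a$ are random. Each item contributes a matrix of rank one, so no term of the determinant uses an item twice. The Toeplitz part $g_{u-v}$ pads subsets with fewer than $\ell$ items. With high probability, the exponents of $F_B$ are therefore exactly the sums of at most $\ell$ distinct items. One determinant covers an entire layer, and color-coding is no longer needed.

\paragraph{Sliding Along the Diagonal}
We are still free to choose the $z_a$. Let $\omega$ be a root of unity, put $z_a=\omega^a$, and evaluate at $x=\omega^{2j}$. Then
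\[
x^az_a^{\,u+v}=\omega^{a((u+j)+(v+j))},\qquad g_{u-v}=g_{(u+j)-(v+j)}.
\]
Thus the values $F_B(1),F_B(\omega^2),F_B(\omega^4),\ldots$ are \emph{consecutive principal minors of a single Toeplitz-plus-Hankel matrix}. We describe each minor by four auxiliary sequences. Moving to the next minor applies a $4\times4$ polynomial matrix of constant degree to these sequences, and the next $k$ moves depend on only $\Oh(k)$ of their entries. Divide and conquer then performs $k$ moves in time $\tOh(k)$ and space $\Oh(k)$.

\subsection{Further Related Work}

Our algebraic ingredients have classical sources. Camerini, Galbiati and Maffioli~\cite{CGM} used determinants of sums of rank-one matrices as generating functions for exact-weight problems. The Vandermonde factorization of a Hankel matrix of power sums underlies sparse interpolation~\cite{BT}. Shifted determinants that expand into sums over subsets are familiar from the soliton solutions of the Toda lattice~\cite{Toda}, which suggested our construction. Fast recurrences for neighboring Toeplitz or Hankel systems are known from Pad\'e approximation~\cite{BGY,BL,GH}, and we follow their divide-and-conquer scheme. The commutation rule for Toeplitz-plus-Hankel matrices and their description by four special solutions are also known, see~\cite{HJR}. Our contribution is a generating function for \SubsetSum whose values can be produced by such a recurrence. We prove the recurrence that we need in full.

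In terms of the largest item $w$, Jin and Mao~\cite{JM} and Chen, Mao and Zhang~\cite{CMZ} recently obtained time $\Oh(n+w^{1+o(1)})$. In terms of $n$ alone, the bound $2^{n/2}$ was recently broken~\cite{LY,OpenAI}. These are bounds on time in other parameters, and they are incomparable to our results.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary, and $[l,r]$ denotes a range of integers. We use a word RAM with words of $\Theta(\log(n+t))$ bits, or $\Theta(\log(n+m))$ bits for the modular problem. The input is read-only and does not count as working space. We may assume $n,t\ge2$ and that no input number exceeds $t$. An \emph{item} $e$ has a value $a_e$, and $\SUM(Y):=\sum_{e\in Y}a_e$. Different items may have the same value. Whenever a subroutine fails or aborts, our algorithms reject.

\paragraph{Polynomial Arithmetic}
Multiplying polynomials of degree $k$ and inverting power series to order $k$ take $k\polylog k$ field operations and space for $\Oh(k)$ field elements, see~\cite{vzGG}. We also use the Schwartz--Zippel lemma: a non-zero polynomial of total degree $d$ over a finite field $\F$ vanishes at a uniformly random point with probability at most $d/|\F|$.

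\begin{lem}\label{lem:powersums}
Given a stream of $n$ pairs $(c_e,z_e)\in\F^2$, the sums $\sum_ec_ez_e^u$ for $0\le u<k$ can be computed with $(n+k)\polylog(n+k)$ field operations and space for $\Oh(k)$ field elements.
\end{lem}
\begin{proof}
These sums are the first $k$ coefficients of $\sum_ec_e/(1-z_eX)$. Read $k$ pairs at a time, add their fractions along a balanced binary tree in depth-first order, expand the result to order $k$, and add it to a running total.
\end{proof}

For non-zero $z_e$, a range of exponents starting at any $u_0\in\Z$ is handled by replacing $c_e$ with $c_ez_e^{u_0}$.

\paragraph{Roots of Unity}
Since we may round the order of the root of unity, elementary number theory suffices.

\begin{lem}\label{lem:field}
Given integers $2\le m_0\le Q$, we can find an integer $m\in[m_0,2m_0]$, a field $\F$ with $Q\le|\F|\le Q^{\Oh(1)}$, and an element $\omega\in\F$ of order $2m$. This takes time $\sqrt{m_0}\polylog Q$ and $\Oh(\log Q)$ bits of space. The procedure reports failure with probability at most $1/Q$ and is correct otherwise.
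\end{lem}
\begin{proof}
Sample integers $p\in[2m_0+1,4m_0]$ until trial division shows that $p$ is prime, and put $m:=(p-1)/2$. Factor $p-1$ by trial division and sample elements of $\F_p^*$ until a generator $\omega$ is found. Finally, sample monic polynomials of degree $\lceil\log Q/\log p\rceil$ over $\F_p$ until one passes a deterministic irreducibility test~\cite{vzGG}. This polynomial defines $\F$. In each of the three searches a sample succeeds with probability $\Omega(1/\log Q)$, so we may stop after $\Oh(\log^2Q)$ samples.
\end{proof}

We only use polynomially bounded $Q$. A field element then fits in $\Oh(1)$ words, and a field operation takes time $\tOh(1)$.

\paragraph{Blocks and Layers}
A \emph{block} is a set $B$ of items together with an integer \emph{cap} $\ell_B\ge2$. It is \emph{simple} if its items have distinct values. Given a collection of disjoint blocks, a \emph{selection} is a set of their items that contains at most $\ell_B$ items of each block $B$.

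Let $L:=\lceil\log n\rceil$. Following~\cite{Bringmann}, for $1\le i<L$ we let \emph{layer} $i$ consist of the items with $t/2^i<a_e\le t/2^{i-1}$, and layer $L$ of the items with $a_e\le t/2^{L-1}$. A set of at most $n$ items with sum at most $t$ has at most $2^i$ items in layer $i$, for every $i$. The next lemma combines this fact with the standard treatment of multiplicities~\cite{Lawler,KX}.

\begin{lem}\label{lem:layers}
Let $Z$ be a multi-set of at most $n$ positive integers, where $n\ge2$, and let $t\ge0$. In deterministic time $\tOh(n)$ and space $\Oh(n)$ we can compute $2L$ simple blocks with at most $n$ items in total, values in $[1,t]$, and caps that sum to $\Oh(n)$, such that
\begin{enumerate}
\item[(1)] the sum of every selection is a subset sum of $Z$ and is at most $4tL$, and
\item[(2)] every subset sum of $Z$ that is at most $t$ is the sum of a selection.
\end{enumerate}
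\end{lem}
\begin{proof}
While some value $a$ occurs $c\ge3$ times, replace two copies by one item of value $2a$. This preserves the set of subset sums, because $\{0,\ldots,c-2\}+\{0,2\}=\{0,\ldots,c\}$. Discard values above $t$ whenever they occur. There are at most $n$ replacements, and a balanced search tree supports them within the stated bounds.

The remaining items split into two sets, each with distinct values. Cut both sets into layers, and make layer $i$ a block with cap $2^i$. This gives~(2). Each block contributes at most $2^i\cdot t/2^{i-1}=2t$ to a selection, which gives~(1).
\end{proof}

\section{Linear Space Algorithm}\label{sec:main}

In Section~\ref{sec:det} we encode the selections by determinants. In Section~\ref{sec:slide} we compute consecutive minors of a Toeplitz-plus-Hankel matrix. Section~\ref{sec:combine} combines the two and proves Theorem~\ref{thm:main}.

\subsection{A Determinant for Subsets of Bounded Size}\label{sec:det}

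Let $y_e$, one for each item, and $g_u$, for $u\in\Z$, be indeterminates. We write $y^Y:=\prod_{e\in Y}y_e$.

\begin{lem}\label{lem:det}
Let $B$ be a block with cap $\ell$, and let $z_e$, for $e\in B$, be distinct non-zero elements of $\F$. Then
\[
\det\Big(g_{u-v}+\sum_{e\in B}y_ez_e^{\,u+v}\Big)_{0\le u,v<\ell}
=\sum_{Y\subseteq B,\ |Y|\le\ell}c_{B,Y}(g)\,y^Y,
\]
where every $c_{B,Y}$ is a non-zero polynomial in the $g_u$ of degree $\ell-|Y|$.
\end{lem}
\begin{proof}
The determinant is homogeneous of degree $\ell$ in all indeterminates together. It has degree at most one in each $y_e$, since $y_e$ multiplies a matrix of rank one. So an expansion of this form exists, and it remains to show $c_{B,Y}\ne0$.

Let $k:=|Y|$ and set $y_e:=0$ for $e\notin Y$. The Vandermonde matrix $V:=(z_e^u)_{0\le u<k,\,e\in Y}$ is invertible. If $k=\ell$, then setting $g:=0$ leaves $\det(V)^2y^Y\ne0$.

If $k<\ell$, set $g_u:=0$ for all $u\ne k$. The indeterminate $g_k$ occurs exactly at the positions $(v+k,v)$ with $0\le v<\ell-k$. Up to sign, the coefficient of $g_k^{\ell-k}$ is therefore the complementary minor, on rows $[0,k-1]$ and columns $[\ell-k,\ell-1]$. This minor equals
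\[
\det\Big(\sum_{e\in Y}y_ez_e^{\ell-k}\,z_e^{\,u+v}\Big)_{0\le u,v<k}
=\det(V)^2\,y^Y\prod_{e\in Y}z_e^{\ell-k}\ne0,
\]
where an empty determinant is $1$.
\end{proof}

We call $z_e$ the \emph{node} of $e$. Substituting $y_ex^{a_e}$ for $y_e$ defines
\begin{equation}\label{eq:FB}
F_B(x):=\det\Big(g_{u-v}+\sum_{e\in B}y_e\,x^{a_e}z_e^{\,u+v}\Big)_{0\le u,v<\ell_B}.
\end{equation}
For a collection of disjoint blocks, Lemma~\ref{lem:det} gives $\prod_BF_B(x)=\sum_Yc_Y(g)\,y^Yx^{\SUM(Y)}$. Here $Y$ ranges over all selections, and $c_Y:=\prod_Bc_{B,Y\cap B}$ is a non-zero polynomial.

Let $\omega\in\F$ have order $2m$. Then $m\ne0$ in $\F$, and $\sum_{j=0}^{m-1}\omega^{2jd}$ equals $m$ if $m$ divides $d$ and $0$ otherwise. Hence
\begin{equation}\label{eq:C}
C:=\sum_{j=0}^{m-1}\omega^{-2jt}\prod_BF_B(\omega^{2j})
=m\sum_{\substack{Y\text{ selection}\\ \SUM(Y)\equiv t\ (\mathrm{mod}\ m)}}c_Y(g)\,y^Y.
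\end{equation}
Different selections have different monomials $y^Y$. Thus $C$ is a non-zero polynomial in $g$ and $y$ if and only if some selection has sum congruent to $t$. Its degree is at most the sum of the caps. We will evaluate $C$ at a random point.

\subsection{Sliding Along the Diagonal}\label{sec:slide}

In this subsection $(g_u)_{u\in\Z}$ and $(h_u)_{u\in\Z}$ are arbitrary sequences over $\F$, and $M$ is the infinite matrix
\[
M[u,v]:=g_{u-v}+h_{u+v}\qquad(u,v\in\Z).
\]
A \emph{window} is a range $I=[l,r]$ with at least two elements. We write $D(I)$ for the principal minor of $M$ on $I$, and $I^+:=[l-1,r+1]$. A \emph{successor} of $I$ is its \emph{extension} $[l,r+1]$ or, if $|I|\ge3$, its \emph{contraction} $[l+1,r]$. A \emph{walk} is a sequence of windows in which each one is a successor of the previous one.

\begin{lem}\label{lem:walk}
Let $I_0,\ldots,I_k$ be a walk with $I_0=[0,1]$, and suppose that $g_u$ and $h_u$ are given for $|u|\le4k+4$. There is a deterministic algorithm that either aborts or outputs $D(I_0),\ldots,D(I_k)$. It uses $(k+1)\polylog(k+2)$ field operations and space for $\Oh(k+1)$ field elements. It does not abort if all $D(I_j)$ and $D(I_j^+)$ are non-zero.
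\end{lem}

The rest of this subsection proves the lemma. For a sequence $f\colon\Z\to\F$ put $(\Lambda f)(u):=f(u-1)+f(u+1)$. If $f$ has finite support, put $(Mf)(u):=\sum_vM[u,v]f(v)$. Both summands of $M$ satisfy $M[u,v-1]+M[u,v+1]=M[u-1,v]+M[u+1,v]$, and therefore
\begin{equation}\label{eq:commute}
M\Lambda f=\Lambda Mf.
\end{equation}

\paragraph{Frames}
Let $I=[l,r]$ be a window with $D(I)\ne0$, and let $b\in\{l-2,\,l-1,\,r+1,\,r+2\}$. There is a unique sequence $f_{I,b}$ that is supported on $I\cup\{b\}$, has $f_{I,b}(b)=1$, and satisfies $Mf_{I,b}=0$ on $I$. We call the column $\vf_I$ of these four sequences the \emph{frame} of $I$. For $b\in\{l-1,r+1\}$ we have
\begin{equation}\label{eq:schur}
D(I\cup\{b\})=D(I)\cdot(Mf_{I,b})(b).
\end{equation}
To see this, take the submatrix on $I\cup\{b\}$ and add to its column $b$ each column $v\in I$ multiplied by $f_{I,b}(v)$. The new column is zero on $I$ and has the entry $(Mf_{I,b})(b)$ on the diagonal.

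The \emph{$k$-view} of $I$ consists of the entries of the eight sequences $f_{I,b}$ and $Mf_{I,b}$ at all positions within distance $4k$ of $l$ or $r$. It has size $\Oh(k)$, however long the window is. We first show that the $1$-view suffices for one step.

\begin{claim}\label{cl:step}
Let $D(I)\ne0$ and let $I'$ be a successor of $I$. From the $1$-view of $I$ we can compute with $\Oh(1)$ operations an $8\times8$ matrix $A$ with the following properties.
\begin{enumerate}
\item[(1)] If $A$ is invertible, then $D(I')\ne0$, and with $\Oh(1)$ further operations we obtain $D(I')/D(I)$ and matrices $P,P'\in\F^{4\times4}$ such that $\vf_{I'}=(P+P'\Lambda)\,\vf_I$.
\item[(2)] If $D(I')\ne0$ and $D(I^+)\ne0$, then $A$ is invertible.
\end{enumerate}
\end{claim}
\begin{proof}
Write $I=[l,r]$. Let $W$ be the space of sequences $f$ that are supported on $[l-3,r+3]$ and satisfy $Mf=0$ on $[l+1,r-1]$. There are $|I|+6$ unknowns and $|I|-2$ conditions, and the conditions are independent because $D(I)\ne0$. Thus $\dim W=8$. By~\eqref{eq:commute}, the eight sequences $f_{I,b}$ and $\Lambda f_{I,b}$ lie in $W$.

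Note that $[l+1,r-1]\subseteq I'\subseteq[l-3,r+3]$. Define a linear map $\phi$ on $W$ by recording
\[
f(u)\ \text{ for }u\in[l-3,r+3]\setminus I',\qquad\text{and}\qquad
(Mf)(u)\ \text{ for }u\in I'\setminus[l+1,r-1].
\]
These are $5+3$ values for an extension and $7+1$ values for a contraction, so $\phi$ maps $W$ to $\F^8$. Its kernel consists of all sequences supported on $I'$ with $Mf=0$ on $I'$. Hence $\phi$ is bijective if and only if $D(I')\ne0$. Let $A$ have the columns $\phi(f_{I,b})$ and $\phi(\Lambda f_{I,b})$. By~\eqref{eq:commute}, they are determined by the $1$-view of $I$.

For (1), let $A$ be invertible. Then $\phi$ is onto, hence bijective, and $D(I')\ne0$. Moreover, the $f_{I,b}$ and $\Lambda f_{I,b}$ form a basis of $W$. Each member $f_{I',b'}$ of the new frame lies in $W$, and $\phi(f_{I',b'})$ is the unit vector of the coordinate that records $f(b')$. So four columns of $A^{-1}$ express the new frame in our basis, which gives $P$ and $P'$. By~\eqref{eq:schur}, the ratio $D(I')/D(I)$ equals $(Mf_{I,r+1})(r+1)$ for an extension and $1/(Mf_{I',l})(l)$ for a contraction. The first value is part of the $1$-view. The second is computed from the $1$-view using $M\vf_{I'}=(P+P'\Lambda)M\vf_I$.

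For (2), the map $\phi$ is bijective, so it suffices to show that the eight sequences are linearly independent. The frame is a basis of the space $U$ of sequences supported on $[l-2,r+2]$ with $Mf=0$ on $I$. We therefore have to show that $f\in U$ and $\Lambda f\in U$ together imply $f=0$. Applying $\Lambda$ to a non-zero sequence moves both ends of its support outwards by one, so such an $f$ is supported on $I^+$. Furthermore,
\[
0=(M\Lambda f)(l)=(Mf)(l-1)+(Mf)(l+1)=(Mf)(l-1),
\]
since $l+1\in I$. In the same way $(Mf)(r+1)=0$. Thus $Mf$ vanishes on $I^+$, and $D(I^+)\ne0$ gives $f=0$.
\end{proof}

\paragraph{Many Steps at Once}
A product of $k$ matrices of the form $P+P'\Lambda$ is a $4\times4$ matrix $\Theta$ of polynomials in $\Lambda$ of degree at most $k$. By~\eqref{eq:commute} it commutes with $M$. We have $\Lambda=E+E^{-1}$, where $E$ shifts a sequence by one position, and we store the entries of $\Theta$ as Laurent polynomials in $E$ with exponents in $[-k,k]$. Multiplying two such matrices, or applying one to stretches of $\Oh(k)$ consecutive entries, then amounts to $\Oh(1)$ polynomial multiplications of degree $\Oh(k)$. This leads to Algorithm~\ref{alg:walk}.

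\begin{algorithm}[ht]
\caption{$\Walk(I_0,\ldots,I_k)$: Given the $k$-view of $I_0$, prints all ratios $D(I_j)/D(I_{j-1})$ and returns $\Theta$ with $\vf_{I_k}=\Theta\,\vf_{I_0}$, or aborts}\label{alg:walk}
\begin{algorithmic}[1]
\If{$k=1$}
  \State compute $A$ as in Claim~\ref{cl:step}, and abort if it is singular
  \State print $D(I_1)/D(I_0)$ and \Return $P+P'\Lambda$
\EndIf
\State $k_1:=\lceil k/2\rceil$, \ $k_2:=k-k_1$
\State $\Theta_1:=\Walk(I_0,\ldots,I_{k_1})$
\State compute the $k_2$-view of $I_{k_1}$ from $\vf_{I_{k_1}}=\Theta_1\vf_{I_0}$ and $M\vf_{I_{k_1}}=\Theta_1M\vf_{I_0}$\label{line:view}
\State $\Theta_2:=\Walk(I_{k_1},\ldots,I_k)$
\State \Return $\Theta_2\Theta_1$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:walk}]
Compute the $2\times2$ determinant $D(I_0)$ and abort if it is zero. Otherwise compute the frame of $I_0$, whose members are supported on $[-2,3]$. Each entry of the $k$-view of $I_0$ then follows from the given $g_u,h_u$ with $\Oh(1)$ operations. If $k\ge1$, run $\Walk$ and multiply up the printed ratios.

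We check that line~\ref{line:view} has the data it needs. Each endpoint of $I_{k_1}$ is within distance $k_1$ of the corresponding endpoint of $I_0$, and $\Theta_1$ involves shifts by at most $k_1$. So the line reads only positions within distance $4k_2+2k_1\le4k$ of the endpoints of $I_0$. Correctness now follows by induction from Claim~\ref{cl:step}(1), and the guarantee about aborting follows from Claim~\ref{cl:step}(2).

The number of operations satisfies $T(k)\le T(k_1)+T(k_2)+k\polylog k$. The two recursive calls reuse the same memory, so the space satisfies $S(k)\le S(\lceil k/2\rceil)+\Oh(k)$. These recurrences give the stated bounds.
\end{proof}

\subsection{Evaluating in Batches}\label{sec:combine}

Let $\omega$ have order $2m$. For a simple block with values in $[0,m-1]$ we always choose the nodes
\[
z_e:=\omega^{a_e}.
\]
They are distinct and non-zero, as Lemma~\ref{lem:det} requires.

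\begin{lem}\label{lem:batch}
Let $B$ be a simple block with values in $[0,m-1]$ and $|B|+\ell_B=\Oh(s)$. Given values in $\F$ for the $y_e$ and $g_u$, and given $0\le j_0<m$, we can compute $F_B(\omega^{2j})$ for all $j_0\le j<j_0+s$, or abort, in time $\tOh(s)$ and space $\Oh(s)$. If everything except $g_0$ is fixed, then only $\Oh(s^2)$ values of $g_0$ cause an abort.
\end{lem}
\begin{proof}
Let $\ell:=\ell_B$ and $h_u:=\sum_{e\in B}y_e\,\omega^{a_e(2j_0+u)}$, and define $M$ as in Section~\ref{sec:slide}. Then
\[
M[j+u,\,j+v]=g_{u-v}+\sum_{e\in B}y_e\big(\omega^{2(j_0+j)}\big)^{a_e}z_e^{\,u+v}.
\]
Comparing with~\eqref{eq:FB} shows that $F_B(\omega^{2(j_0+j)})=D([j,j+\ell-1])$.

Start at $[0,1]$, perform $\ell-2$ extensions, and then perform $s-1$ times an extension followed by a contraction. This walk has length $\Oh(s)$ and visits all the required windows. We compute the $\Oh(s)$ necessary values $h_u$ by Lemma~\ref{lem:powersums} and apply Lemma~\ref{lem:walk}.

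The variable $g_0$ occurs exactly on the diagonal of $M$, so every $D(I)$ is a monic polynomial of degree $|I|$ in $g_0$. An abort requires $g_0$ to be a root of one of $\Oh(s)$ such polynomials, each of degree at most $\ell+3$.
\end{proof}

\begin{algorithm}[ht]
\caption{Decides whether some selection has sum congruent to $t$ modulo $m$}\label{alg:main}
\begin{algorithmic}[1]
\State choose all $y_e$, and all $g_u$ with $|u|<\max_B\ell_B$, independently and uniformly from $\F$
\State treat all other $g_u$ as $0$, and set $C:=0$
\State partition $[0,m-1]$ into $\lceil m/n\rceil$ ranges of length at most $n$, called \emph{batches}
\For{each batch $J$}
  \State $R_j:=\omega^{-2jt}$ for all $j\in J$
  \For{each block $B$}
    \State $R_j:=R_j\cdot F_B(\omega^{2j})$ for all $j\in J$ \Comment{Lemma~\ref{lem:batch} with $s=n$}
  \EndFor
  \State $C:=C+\sum_{j\in J}R_j$
\EndFor
\State accept if and only if $C\ne0$
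\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:core}
Suppose that we are given $\Oh(\log n)$ simple blocks with at most $n$ items in total, values in $[0,m-1]$, and caps that sum to $\Oh(n)$. Suppose that we are also given a field $\F$ with $(n+m)^4\le|\F|\le(n+m)^{\Oh(1)}$ and an element $\omega\in\F$ of order $2m$. Then Algorithm~\ref{alg:main} runs in time $\tOh(n+m)$ and space $\Oh(n)$. If some selection has sum congruent to $t$ modulo $m$, it accepts with probability $1-\Oh(1/(n+m))$. Otherwise it rejects.
\end{proposition}
\begin{proof}
Each of the $\lceil m/n\rceil$ batches takes time $\tOh(n)$. Batches and blocks are processed one after another in the same $\Oh(n)$ words.

Unless it aborts, the algorithm evaluates~\eqref{eq:C} exactly. Thus it never accepts if there is no suitable selection. If there is one, then $C$ is a non-zero polynomial of degree $\Oh(n)$ in the variables chosen at random, and it vanishes with probability $\Oh(n/|\F|)$. By Lemma~\ref{lem:batch} and a union bound, an abort has probability $\Oh(\lceil m/n\rceil\,n^2\log n/|\F|)$. Both terms are $\Oh(1/(n+m))$.
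\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute the blocks of Lemma~\ref{lem:layers}. Apply Lemma~\ref{lem:field} with $m_0:=4tL+1$ and $Q:=(n+2m_0)^4$. Every selection has sum less than $m$, and $t<m$, so a sum congruent to $t$ is equal to $t$. By Lemma~\ref{lem:layers}, a selection with sum $t$ exists if and only if $(Z,t)$ is a yes-instance. Since $m=\Oh(t\log n)$, Proposition~\ref{prop:core} gives the theorem.
\end{proof}

\section{Sublinear Space Algorithm}\label{sec:tradeoff}

We now prove Theorem~\ref{thm:tradeoff}. Algorithm~\ref{alg:main} uses linear space for two reasons: its determinants are large, and it stores a random value $y_e$ for every item. We address these in turn.

Let $N:=2^L$, so that $n\le N<2n$. Changing $s$ by a factor of at most two, we may assume that it is a power of two with $2\le s\le N$. We regard the input as an array with positions $[0,N-1]$, some of which are empty.

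\subsection{Smaller Blocks}

We split each layer at random into groups. As in~\cite{JVW}, we need a partition that has a short description and whose classes can be listed quickly.

Let $\kappa:=\lceil3\log(n+t)\rceil$. Choose $\sigma\colon[0,N-1]\to[0,N-1]$ with uniform, $\kappa$-wise independent values, by taking a random polynomial of degree less than $\kappa$ over the field with $N$ elements. For layer $i$ put
\[
G_i:=\min\{2^i,\,N/s\},\qquad\mu_i:=2^i/G_i,\qquad t_i:=\lfloor6\kappa t/G_i\rfloor.
\]
For $0\le\gamma<G_i$, the \emph{group} $(i,\gamma)$ consists of the items of layer $i$ at the positions
\[
\rho\,G_i+\big((\gamma+\sigma(\rho))\bmod G_i\big),\qquad0\le\rho<N/G_i.
\]
The groups partition the input, and a group of layer $i$ can be listed in time $\tOh(N/G_i)$.

\begin{lem}\label{lem:load}
Fix $Y\subseteq Z$ with $\SUM(Y)\le t$. With probability $1-\Oh(1/(n+t))$, every group $(i,\gamma)$ contains at most $3\kappa\mu_i$ items of $Y$, and these sum to at most $t_i$.
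\end{lem}
\begin{proof}
The number $X$ of items of $Y$ in a fixed group is a sum of $\kappa$-wise independent indicator variables, one for each $\rho$. Since $Y$ has at most $2^i$ items in layer $i$, we have $\Ex[X]\le\mu_i$, and hence $\Ex\binom X\kappa\le\mu_i^\kappa/\kappa!$. As $\mu_i\ge1$, we also have $\binom{3\kappa\mu_i}{\kappa}\ge(2\kappa\mu_i)^\kappa/\kappa!$. Markov's inequality gives $\Pr[X\ge3\kappa\mu_i]\le2^{-\kappa}$, and we take a union bound over the at most $LN$ groups. Finally, $3\kappa\mu_i$ items of layer $i$ sum to at most $3\kappa\mu_i\cdot t/2^{i-1}=6\kappa t/G_i$.
\end{proof}

We turn the groups into blocks as follows.
\begin{itemize}
\item If $G_i=2^i$, then each group of layer $i$ becomes one block with cap $3\kappa$. We call these blocks \emph{direct}. They may be large and need not be simple.
\item Otherwise $G_i=N/s$, so each group of layer $i$ has at most $s$ items. We replace it by the simple blocks that Lemma~\ref{lem:layers} produces with size bound $s$ and target $t_i$. Since that construction is deterministic, we can repeat it whenever these blocks are needed.
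\end{itemize}
The sum of any selection is a subset sum of $Z$, and it is at most $\sum_iG_i\cdot4t_iL\le24\kappa tL^2$. On a yes-instance, Lemmas~\ref{lem:load} and~\ref{lem:layers} show that with probability $1-\Oh(1/(n+t))$ some selection has sum $t$. The blocks have at most $n$ items in total, and their caps sum to $\tOh(n)$.

We apply Lemma~\ref{lem:field} with $m_0:=24\kappa tL^2+1$ and $Q:=(n+2m_0)^{15}$. Then $m=\tOh(t)$, and the congruence in~\eqref{eq:C} is again an equality.

Number the items arising from group $(i,\gamma)$ consecutively, starting at $(i-1)N+\gamma N/G_i$. From now on we identify each item with its number $e\in[0,LN-1]$. An item $e$ of a direct block receives as its node the $(e+1)$-th non-zero element of $\F$, in the order of their digit representations. In all other blocks we keep $z_e=\omega^{a_e}$. In both cases Lemma~\ref{lem:det} applies, so~\eqref{eq:C} holds.

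\subsection{Fewer Random Bits}

We generate all $y_e$ from $\Oh(\log n)$ random values. The argument is an instance of the level-by-level isolation of Agrawal, Gurjar, Korwar and Saxena~\cite{AGKS}.

Find a prime $q$ with $(n+m)^{12}\le q\le2(n+m)^{12}$, by sampling and primality testing~\cite{AKS}. Let $K:=2L$ and choose $r_1,\ldots,r_K\in[0,q-1]$ independently and uniformly. For a set $Y$ of items define the integers
\[
w_k(Y):=\sum_{e\in Y}(r_k^{\,e}\bmod q),\qquad k=1,\ldots,K.
\]

\begin{lem}\label{lem:isolate}
Fix the blocks and suppose that some selection has sum $t$. With probability $1-\Oh(1/(n+m))$, exactly one selection with sum $t$ minimizes $(w_1,\ldots,w_K)$ lexicographically.
\end{lem}
\begin{proof}
We may assume that there are at least two items. Arrange them as the leaves of a binary tree of height at most $K$ in which every non-empty block is the leaf set of a subtree. A \emph{selection at} a vertex $v$ is a selection that uses only leaves below $v$. Its \emph{type} is the pair consisting of its sum and its size. There are at most $T:=m(n+1)$ types.

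Let $Y$ be a selection at $v$, and let $v'$ be a child of $v$. If we replace the part of $Y$ below $v'$ by a selection at $v'$ of the same type, then we obtain a selection at $v$ with the same type as $Y$. Indeed, either the leaves below $v'$ form a union of whole blocks, or all leaves below $v$ lie in one block. In both cases the caps remain satisfied.

We show by induction on $k$ that, apart from unlikely events, at every vertex of height at most $k$ each occurring type has a unique selection minimizing $(w_1,\ldots,w_k)$. This is clear at the leaves, and uniqueness persists when further weights are appended.

Let $v$ have height $k\ge1$. At each of its two children, every occurring type has a unique minimizer of $(w_1,\ldots,w_{k-1})$. Call the union of two such minimizers, one from each child, a \emph{candidate}. There are at most $T^2$ candidates, and they do not depend on $r_k$. By the replacement property, every selection at $v$ that minimizes $(w_1,\ldots,w_k)$ within its type is a candidate.

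If distinct candidates $Y,Y'$ satisfy $w_k(Y)=w_k(Y')$, then $r_k$ is a root modulo $q$ of the non-zero polynomial $\sum_{e\in Y}X^e-\sum_{e\in Y'}X^e$, which has degree less than $LN$. Hence with probability at least $1-T^4LN/q$ all candidates at $v$ have different values of $w_k$. This completes the induction step.

Summed over the fewer than $n$ inner vertices, the failure probability is at most $nT^4LN/q=\Oh(1/(n+m))$. If no failure occurs, then every minimizer among the selections with sum $t$ is a candidate at the root. These candidates have distinct weight vectors, so the minimizer is unique.
\end{proof}

We introduce new indeterminates $\eta_1,\ldots,\eta_K$ and substitute
\[
y_e:=\prod_{k=1}^K\eta_k^{\,(r_k^e\bmod q)}
\]
in~\eqref{eq:C}. This turns $y^Y$ into $\prod_k\eta_k^{w_k(Y)}$. If the minimizer $Y^*$ in Lemma~\ref{lem:isolate} is unique, then its monomial has the coefficient $m\,c_{Y^*}(g)\ne0$. Thus $C$ remains a non-zero polynomial in $\eta$ and $g$. Its degree is at most $nKq+\tOh(n)=\Oh((n+m)^{14})$.

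\subsection{The Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Choose $\sigma$ and $r_1,\ldots,r_K$ as above. Choose $\eta_1,\ldots,\eta_K$, and all $g_u$ with $|u|$ below the largest cap, independently and uniformly from $\F$. The other $g_u$ are zero. The largest cap is $\Oh(s+\kappa)$, so these choices occupy space $\tOh(s)$. Any $y_e$ can be computed from them in time $\tOh(1)$.

We evaluate $C$ as in Algorithm~\ref{alg:main}, now with batches of $s$ points, and accept if $C\ne0$. Within a batch we process one group at a time.

If the group is represented by simple blocks, we load its at most $s$ items, construct these $\Oh(\log s)$ blocks, and apply Lemma~\ref{lem:batch} to each of them. This takes time and space $\tOh(s)$.

If the group is a direct block $B$ of layer $i$, then the matrix in~\eqref{eq:FB} has order $3\kappa$. At $x=\omega^{2j}$ it is determined by $g$ and the sums
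\[
\sum_{e\in B}(y_ez_e^{\,d})\,(\omega^{2a_e})^j,\qquad0\le d\le6\kappa-2.
\]
For each $d$ we compute this sum for all $j$ in the batch by streaming the items of $B$ through Lemma~\ref{lem:powersums}. We then compute the $s$ determinants by Gaussian elimination. This takes time $\tOh(N/G_i+s)$ and space $\tOh(s)$.

Since $G_i\le N/s$, one batch costs $\sum_iG_i\cdot\tOh(N/G_i+s)=\tOh(n)$. There are $\lceil m/s\rceil=\tOh(t/s)$ batches, so the total time is $\tOh(nt/s)$.

On a no-instance $C$ is identically zero, and we reject. On a yes-instance, Lemmas~\ref{lem:load} and~\ref{lem:isolate} show that $C$ is a non-zero polynomial with probability $1-\Oh(1/(n+t))$. As $|\F|\ge(n+m)^{15}$, it then vanishes at our random point with probability $\Oh(1/(n+m))$. Finally, there are $\tOh(nm)$ calls to Lemma~\ref{lem:batch}, and each aborts with probability $\Oh(s^2/|\F|)$. The total error is $\Oh(1/(n+t))$.
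\end{proof}

\section{Modular Subset Sum}\label{sec:modular}

Proposition~\ref{prop:core} already decides a congruence. The only new issue is that $m$ is now prescribed, so Lemma~\ref{lem:field} may not round it. We use the following unconditional, quantitative form of Linnik's theorem~\cite[Corollary~18.8]{IK}. There is an absolute constant $c$ such that, for all sufficiently large $q$ and all $x\ge q^c$,
\[
\psi(x;q,1):=\sum_{\substack{p\text{ prime},\ k\ge1\\ p^k\le x,\ p^k\equiv1\ (\mathrm{mod}\ q)}}\ln p\;=\;\Omega\Big(\frac{x}{\varphi(q)\sqrt q}\Big),
\]
where $\varphi$ is Euler's function.

\begin{proof}[Proof of Theorem~\ref{thm:modular}]
For bounded $m$ we use dynamic programming. Otherwise put $q:=2m$ and $x:=q^{\max\{\lceil c\rceil,4\}}$. Proper prime powers contribute only $\Oh(\sqrt x)$ to $\psi$, so there are $\Omega(x/(q^{3/2}\log x))$ primes $p\le x$ with $p\equiv1\pmod q$. A random integer $p\le x$ in this residue class is therefore prime with probability $\Omega(1/(\sqrt m\log m))$. Using~\cite{AKS}, we find such a prime with high probability in time $\tOh(\sqrt m)$ and space $\tOh(1)$.

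For a random $\alpha\in\F_p^*$, the element $\omega:=\alpha^{(p-1)/q}$ has order $q$ with probability $\varphi(q)/q=\Omega(1/\log m)$. We can test this after factoring $q$ by trial division, and we repeat until it holds. As in Lemma~\ref{lem:field}, we then pass to an extension field of size at least $(n+m)^4$.

Next we reduce multiplicities. While some residue $a$ occurs at least three times, we replace two copies by $2a\bmod m$. As in Lemma~\ref{lem:layers}, this preserves the attainable residues and ends after at most $n$ steps. The remaining items split into two simple blocks. We give both the cap $n$, so that every subset is a selection, and apply Proposition~\ref{prop:core}.
\end{proof}

\section{Conclusion}

We showed that near-linear pseudopolynomial time for \SubsetSum needs only $\Oh(n)$ words of memory, which resolves the open problem of~\cite{Bringmann}. Below linear space we obtained the time--space product $\tOh(nt)$ throughout, and the near-linear algorithm carries over to sums modulo any integer. In each case the gain comes from weighting subsets by determinants, which makes consecutive values of the generating function cheap to compute from one another.

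Three questions remain open. Our algorithms use randomness to prevent cancellation in~\eqref{eq:C} and to avoid singular windows, and we do not know a deterministic algorithm with the same bounds. We also do not know whether near-linear time is possible in space $\tOh(n^{1-\varepsilon})$. Finally, it would be very interesting to attain the running time $\Oh(n+w^{1+o(1)})$ of~\cite{JM,CMZ} in polynomial space.

\end{document}
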